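\documentclass[leqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}{Lemma}[section]
\numberwithin{equation}{section}

\def\R{{\mathbb{R}}}
\def\E{{\mathbb{E}}}
\def\P{{\mathbb{P}}}
\def\d{{\rm d}}

\begin{document}

\title[Selection of the minimal wave]{\bf The selection principle for Brunet--Derrida particle systems with nonlocal dispersal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ particles on the line that reproduce with random displacements, their number being kept constant by removing the leftmost ones. For large $N$ they follow a nonlocal free boundary problem. We prove the strong selection principle: seen from its leftmost particle, the stationary empirical distribution converges to the minimal travelling wave as $N\to\infty$, with an explicit rate. We also show that light-tailed solutions of the free boundary problem converge to this wave, and we locate their free boundary up to $o(1)$. The results hold both in continuous time and with discrete generations, and the kernel need not be symmetric or log-concave.
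\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the large time behaviour of branching-selection particle systems with jumps, and of the nonlocal free boundary problem that describes them when the population is large. We show that both select the slowest of the available travelling waves.

The question has its origin in the Fisher--KPP equation. This equation has a wave for every speed above a minimal one, and step-like data converge to the slowest \cite{KPP}, with a logarithmic delay \cite{Br}. Brunet and Derrida \cite{BD1,BD2} studied the effect of a finite population on such fronts. A system with $N$ particles has a single asymptotic speed. The \emph{weak selection principle} states that this speed tends to the minimal one as $N\to\infty$. The \emph{strong selection principle} states that the stationary shape of the population tends to the minimal wave; see \cite{GJ}.

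For Brownian particles the problem is now understood. The hydrodynamic limit is a free boundary problem for the heat equation \cite{DFPS,BBP}. Berestycki and Tough \cite{BT} proved the strong selection principle, and the large time behaviour of the free boundary problem is described in \cite{BPT}. The proof in \cite{BT} relies on the stretching lemma, a consequence of the zero number property of one-dimensional parabolic equations. General convolution equations do not have this property.

Let us describe the nonlocal model of Durrett and Remenik \cite{DR}. There are $N$ particles on the line. Each one gives birth at rate one to a child, displaced from its parent by a random amount with density $\rho$, and after every birth the leftmost particle is removed. As $N\to\infty$ the density of particles solves
\begin{equation}\label{eq:DR}
\partial_t f=\rho*f\ \text{ for }x>\gamma(t),\qquad f=0\ \text{ for }x<\gamma(t),\qquad \int_\R f(t,\cdot)=1 .
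\end{equation}
Thus the free boundary $\gamma$ is determined by a balance of mass. For symmetric kernels with exponential moments, it is proved in \cite{DR} that \eqref{eq:DR} has a travelling wave with speed $c$ exactly when $c\ge a$, where $a$ is the speed of the branching random walk without selection. It is also shown there that the system seen from its leftmost particle has a unique stationary law, and that its speed tends to $a$. Two questions remain. Does the stationary shape converge to the wave with speed $a$? Do solutions of \eqref{eq:DR} converge to it? As far as we know both have been open, as has the first one for the model with discrete generations, whose speed was determined to order $(\log N)^{-2}$ by B\'erard and Gou\'er\'e \cite{BG}.

Section~\ref{sect:FB} is devoted to \eqref{eq:DR}. Its main result, Theorem~\ref{teo:flat}, says that a solution whose free boundary stays reasonably close to a line with slope $a$ during a long time interval is very close to the minimal wave. We deduce that light-tailed solutions converge to this wave and that
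$$
\gamma(t)=at-\frac3{2\lambda}\log t+x_\infty+o(1),
$$
where $\lambda$ is the decay rate of the wave.

In Section~\ref{sect:N} we prove the strong selection principle. If $F^N(x)$ is the fraction of particles lying more than $x$ units ahead of the leftmost one, and $w$ is the tail of the minimal wave, then in the stationary regime
$$
\E\sup_{x\in\R}|F^N(x)-w(x)|\le C(\log N)^{-1/80}.
$$
We have not tried to optimize the exponent. Discrete generations are treated in Section~\ref{sect:discrete}.

The method comes from the work of Cort\'azar, Quir\'os and Wolanski \cite{CQW} on a nonlocal Stefan problem. They control the free boundary through the mass lost across it. Once the boundary is almost at rest, they restart the problem and trap the solution between the solutions in two fixed half-lines. The behaviour of these is given by a common first moment and by the harmonic function of the nonlocal operator in a half-line. An exponential change of variables puts \eqref{eq:DR} in a similar situation. However, our boundary need not converge, and for the random data produced by the particles we have no control of the first moment. We therefore work in a finite time window, and choose the restarting time by a pigeonhole argument.

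Two other ideas are borrowed. Matching a Dirichlet problem with the wave in an intermediate region is the approach of \cite{HNRR,NRR} to the Fisher--KPP equation. Using the upper bound on the speed of the particles to exclude faster waves is the strategy of \cite{BT}.

Let us finally mention that the logarithmic delay is known for branching random walks \cite{Ai} and for nonlocal Fisher--KPP equations without a free boundary \cite{Gr,Ro}. It was computed for a lattice analogue of \eqref{eq:DR} in \cite{BD3}. Fisher--KPP fronts with the Stefan condition of \cite{CQW} are of a different nature, since their speed depends on the Stefan coefficient \cite{DLZ}.

\section{The free boundary problem}\label{sect:FB}

We write the problem in terms of the tail of the distribution. This allows for data with atoms, which we will need later.

\medskip

\noindent\emph{Notation. } Let $\rho$ be a probability density on $\R$ and $\varphi(\theta)=\int e^{\theta x}\rho(x)\,\d x$. We always assume that
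\begin{equation}\label{eq:H}
\text{there is $\lambda>0$ such that $\varphi$ is finite near $\lambda$ and $\lambda\varphi'(\lambda)=\varphi(\lambda)$.}
\end{equation}
This holds for Gaussian and Laplace kernels, and for every compactly supported kernel that charges $(0,\infty)$. We set
$$
a=\varphi'(\lambda)=\min_{\theta>0}\frac{\varphi(\theta)}\theta,\qquad \sigma^2=\varphi''(\lambda),
$$
and fix $\delta>0$ such that $p:=\int_\delta^\infty\rho>0$. We denote by $P_t$ the convolution with $\sum_{j\ge0}t^j\rho^{*j}/j!$, and by $\|\cdot\|$ the supremum norm on $\R$. Unless otherwise stated, positive constants $c$, $C$ depend only on $\rho$.

\medskip

\noindent\textsc{Problem (FB)}: Given a probability measure $f_0$ with support bounded from below, and $F_0(x)=f_0((x,\infty))$, find a measurable $F:[0,\infty)\times\R\to[0,1]$ such that
$$
F=\min\{1,U\},\qquad U(t,x)=F_0(x)+\int_0^t(\rho*F(u,\cdot))(x)\,\d u .
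$$

\subsection{Existence and uniqueness}

\begin{lema}\label{lem:existence}
Problem {\rm (FB)} has a unique solution. Each $F(t,\cdot)$ is the tail of a probability measure $f_t$, and $\gamma(t):=\min\operatorname{supp}f_t$ is nondecreasing. If $G$ is another solution and $s<t$, then
\begin{equation}\label{eq:sub}
(F-G)_+(t,\cdot)\le P_{t-s}(F-G)_+(s,\cdot).
\end{equation}
Moreover,
\begin{equation}\label{eq:growth}
F(t+u,x)\ge\min\{1,e^{pu}F(t,x)\},\qquad F(t+1,x+a+\delta)\ge cF(t,x).
\end{equation}
\end{lema}

\begin{proof}
The map $F\mapsto\min\{1,U\}$ is a contraction for the norm $\sup_te^{-2t}\|F(t,\cdot)\|$. It preserves the class of functions that are nonincreasing and right-continuous in $x$ and vanish at $+\infty$. The fixed point is nondecreasing in $t$, hence so is $\gamma$.

Since $\min\{1,\min\{1,\alpha\}+\beta\}=\min\{1,\alpha+\beta\}$ for $\beta\ge0$, the problem can be restarted at any time. Therefore
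$$
(F-G)_+(t,\cdot)\le(F-G)_+(s,\cdot)+\int_s^t\rho*(F-G)_+(u,\cdot)\,\d u,
$$
and iteration gives \eqref{eq:sub}.

Finally, $(\rho*F)(t,x)\ge pF(t,x-\delta)\ge pF(t,x)$. This gives the first inequality in \eqref{eq:growth}. By induction it also gives $F(t+u,x+j\delta)\ge F(t,x)(pu)^j/j!$ for $u\le1$, and the second one follows.
\end{proof}

In particular, ordered data give ordered solutions, and $\|F-G\|$ grows at most like $e^t$.

\subsection{Balance of mass and comparison}
We pass to the frame that moves with speed $a$, and put
$$
b(t)=\gamma(t)-at,\qquad v_t(\d y)=e^{\lambda y}f_t(at+\d y),
$$
$$
V(t,y)=e^{\lambda y}F(t,at+y)=\int_{(y,\infty)}e^{-\lambda(z-y)}\,v_t(\d z).
$$
Let $Y_t+at$ be the compound Poisson process with jump intensity $e^{\lambda x}\rho(x)\,\d x$. By \eqref{eq:H}, in the new variables $P_t$ becomes the convolution with the law of $Y_t$. The process $Y$ is centred, has variance $\sigma^2t$ and small exponential moments, and $\E e^{-\lambda Y_t}=e^t$.

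We will use the Koml\'os--Major--Tusn\'ady theorem \cite{KMT} in the following form: $Y$ can be coupled with a standard Brownian motion $B$ so that
\begin{equation}\label{eq:KMT}
\P\Big(\sup_{u\le\tau}|Y_u-\sigma B_u|>\Delta\Big)\le Ce^{-c\Delta}\qquad\text{if }\tau\ge2,\ \Delta\ge C\log\tau .
\end{equation}
The theorem gives this at integer times, and the oscillations over unit intervals have exponential tails. Recall also that the transition density of $\sigma B$ killed at $0$ is
\begin{equation}\label{eq:kernel}
\Big(\frac2{\pi\sigma^2\tau}\Big)^{1/2}e^{-\frac{y^2+z^2}{2\sigma^2\tau}}\sinh\frac{yz}{\sigma^2\tau}\le C\tau^{-3/2}yz,\qquad y,z>0.
\end{equation}

\begin{lema}\label{lem:balance}
Let $s<t$, $\tau=t-s$, and let $g\ge0$ be measurable.
\begin{itemize}
\item[(i)] There are measures $\mu_u(\d y)=e^{\lambda y}R_u(\d y)$, with $R_u$ a probability measure on $(-\infty,b(u)]$, such that
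$$
\int g\,\d v_t+\int_s^t\!\!\int\E g(z+Y_{t-u})\,\mu_u(\d z)\,\d u=\int\E g(z+Y_\tau)\,v_s(\d z).
$$
\item[(ii)] If $b\le K$ in $[s,t]$, then
$$
\int g\,\d v_t\ge\int\E\Big[g(z+Y_\tau);\ z+\inf_{[0,\tau]}Y>K\Big]\,v_s(\d z).
$$
If $b\ge-K$ in $[s,t]$, the reverse inequality holds with the condition $z+\inf_{[0,\tau]}Y\ge-K$.
\item[(iii)] If $\widetilde V$ corresponds to another solution and $D=(V-\widetilde V)_+$, then $D(t,y)\le\E D(t-\vartheta,y-Y_\vartheta)$ for every stopping time $\vartheta\le t$.
\end{itemize}
\end{lema}

\begin{proof}
(i) Except for the countably many $x$ at which $\gamma$ stops, we have for almost every $u$
$$
\partial_uF(u,x)=(\rho*F)(u,x)-(\rho*F)(u,x)\mathbf 1_{\{x<\gamma(u)\}}.
$$
The last term is the tail of a probability measure $\widehat R_u$ on $(-\infty,\gamma(u)]$. Hence
\begin{equation}\label{eq:measure}
f_t=f_s+\int_s^t(\rho*f_u-\widehat R_u)\,\d u.
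\end{equation}
Duhamel's formula gives $f_t+\int_s^tP_{t-u}\widehat R_u\,\d u=P_\tau f_s$, which is (i) in the original variables.

(ii) If $b\le K$, then \eqref{eq:measure} and the monotonicity of $\gamma$ give
$$
f_u\ge\mathbf 1_{(au+K,\infty)}\Big(f_s+\int_s^u\rho*f_r\,\d r\Big),\qquad s\le u\le t.
$$
Iteration produces the part of the series for $P_\tau f_s$ in which each position is above the line $x=au+K$ at the end of its holding time. As the line is increasing, these are the paths that stay above it. If $b\ge-K$, we iterate instead the reverse inequality, with $\mathbf 1_{[au-K,\infty)}$. The remainder after $j$ steps has mass at most $\tau^j/j!$.

(iii) By \eqref{eq:sub} and the Markov property, $D(t-u,y-Y_u)$ is a submartingale. It is right-continuous, because $F(\cdot,x)$ is continuous and $y-Y_u+a(t-u)$ is piecewise constant. Optional stopping gives the result.
\end{proof}

As a first application we show that the free boundary cannot lag much behind a line with slope $a$, whatever the datum.

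\begin{prop}\label{prop:lower}
Every solution satisfies $b(t)-b(s)\ge-C\log(2+t-s)$ for $s\le t$.
\end{prop}

\begin{proof}
Since $F(s,\cdot)\ge\mathbf 1_{(-\infty,\gamma(s))}$, by comparison we may take $s=0$ and $f_0$ the Dirac mass at $0$. Then $v_t(\R)\le1$, so that $F(t,at+y)\le e^{-\lambda y}$ and $b\le0$.

Let $\tau$ be large, and take $\Delta=C_1\log\tau$ so that the probability in \eqref{eq:KMT} is at most $\tau^{-2}$. Let $j=\lceil(2\Delta+1)/\delta\rceil$. By \eqref{eq:growth}, $F(j,aj+2\Delta)\ge c^j$. If $C_2$ is large, $F(j,aj+C_2\Delta)\le c^j/2$. Hence $v_j((2\Delta,C_2\Delta])\ge\tau^{-C}$.

By \eqref{eq:kernel}, for $z$ in this interval the path $z+\sigma B$ stays above $\Delta$ up to time $\tau$ and ends below $3\Delta$ with probability at least $c\tau^{-3/2}$. Lemma~\ref{lem:balance}(ii) and \eqref{eq:KMT} give $v_{j+\tau}((0,4\Delta])\ge\tau^{-C}$. Therefore $F(j+\tau,a(j+\tau))\ge\tau^{-C}$, with a larger $C$. By \eqref{eq:growth}, $\gamma(\tau+C\log\tau)\ge a\tau$. This proves the result for large $t$, and for bounded $t$ it follows from the monotonicity of $\gamma$.
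\end{proof}

\subsection{The minimal wave}
The wave is obtained in \cite{DR} from a Wiener--Hopf equation. We construct it again, since we need its behaviour at infinity and we do not assume symmetry.

For $y>0$ let $\psi(y)$ be the expected position of $Y$ when it first enters $[y,\infty)$, and let $\psi=0$ in $(-\infty,0]$. The entrance occurs at a jump, and $Y$ observed at its jump times is a centred random walk with exponential moments. Its ladder height $\mathcal H$ has a finite second moment, and by Lorden's inequality \cite{Lo} the mean overshoot is at most $\E\mathcal H^2/\E\mathcal H$. Thus
$$
y\le\psi(y)\le y+C\quad\text{for }y>0.
$$
Conditioning on the first jump, we see that $\psi$ is harmonic in the half-line:
\begin{equation}\label{eq:psi}
\psi(y)=\int_0^\infty e^{-a\lambda u}\int_\R\psi(y+au-x)\,e^{\lambda x}\rho(x)\,\d x\,\d u,\qquad y>0.
\end{equation}
Define
$$
w(y)=c_*\int_y^\infty e^{-\lambda z}\psi(z)\,\d z,
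$$
with $c_*$ chosen so that $w=1$ in $(-\infty,0]$. Then \eqref{eq:psi} reads $-aw'=\rho*w$ in $(0,\infty)$. Hence $w(x-at)$ solves Problem (FB). The function $w$ is Lipschitz, and
\begin{equation}\label{eq:W}
e^{\lambda y}w(y)=\frac{c_*}\lambda\,y+O(1)\quad\text{for }y\ge0 .
\end{equation}
By Proposition~\ref{prop:lower} there are no slower waves.

The next lemma recovers the position of the free boundary from information in the supremum norm.

\begin{lema}\label{lem:centre}
If $\varepsilon$ is small and $\|F(t,\cdot)-w(\cdot-\beta)\|\le\varepsilon$, then the points $x_\pm=\beta+a\pm C\varepsilon$ satisfy
$$
U(t+1,x_-)\ge1+\varepsilon,\qquad U(t+1,x_+)\le1-\varepsilon.
$$
Hence $x_-\le\gamma(t+1)\le x_+$, and $\|F(t+1,\gamma(t+1)+\cdot)-w\|=O(\varepsilon)$.
\end{lema}

\begin{proof}
Let $\widetilde U=F(t,\cdot)+\int_t^{t+1}\rho*F$. Then $U(t+1,\cdot)\ge\widetilde U$, with equality where $\widetilde U<1$. By \eqref{eq:sub}, $\widetilde U$ differs by at most $e\varepsilon$ from the corresponding function for the wave. For $0\le h\le a$, the latter equals $w(h)\le1-ch$ at $\beta+a+h$. It is at least $1+ph/a$ at $\beta+a-h$, since this point is saturated during the last $h/a$ units of time.
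\end{proof}

\subsection{Asymptotic behaviour}
In the next three lemmas $K$ is a large integer, $\ell=K^6$, and we assume that
\begin{equation}\label{eq:flat}
|b(u)|\le K\quad\text{for }0\le u\le K^{70}.
\end{equation}
We will show that $v$ has an almost linear density at distances of order $\ell$ from the boundary, and then that this forces $F$ to be close to a wave. The first step is an upper bound: there cannot be much mass ahead, because it would have to be lost through the boundary.

\begin{lema}\label{lem:tail}
If $s\le K^{32}$ and $z$ is an integer with $3K\le z\le K^{33}$, then
$$
v_s((-\infty,z])\le Cz^2e^{\lambda K},\qquad F(s,as+z)\le Ce^{-cz}.
$$
\end{lema}

\begin{proof}
Apply Lemma~\ref{lem:balance}(i) with $\tau=z^2$ and $g=\mathbf 1_{(-\infty,-K)}$. The first term vanishes and the second is at most $z^2e^{\lambda K}$. The right-hand side is at least $\P(Y_{z^2}<-2z)\,v_s((-\infty,z])$, and this probability is bounded from below by the central limit theorem.

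For $u=\lfloor z/(2a)\rfloor$ we have $\gamma(s+u)<as+z$. Hence $e^{pu}F(s,as+z)<1$, by \eqref{eq:growth}.
\end{proof}

We call a quantity \emph{negligible} if it is $O(e^{-cK^2})$. Let $s,\tau\le K^{32}$ and $0\le g(y)\le\min\{1,e^{\lambda(4\ell-y)}\}$, and consider the integral $\int\E g(z+Y_\tau)\,v_s(\d z)$. The points $z>K^{33}$ contribute at most $e^{4\lambda\ell+\tau}F(s,as+K^{33})$, which is negligible. The other points have total mass $O(K^{66}e^{\lambda K})$, so for them events of negligible probability give a negligible contribution. In particular, by \eqref{eq:KMT}, in such integrals we may assume that $|Y-\sigma B|\le K^2$ in $[0,\tau]$.

We now restart the problem at a time $s$. Let
$$
n_s=v_s((-\infty,\ell]),\qquad A_s(\tau)=\sqrt{\frac2\pi}\,\frac1{\sigma^3\tau^{3/2}}\int_{(\ell,K^{17}]}z\,e^{-\frac{z^2}{2\sigma^2\tau}}\,v_s(\d z).
$$
Observe that $\tau^{3/2}A_s(\tau)$ is nondecreasing, and that
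\begin{equation}\label{eq:slow}
A_s(\tau')=A_s(\tau)(1+O(K^{-6}))\quad\text{if }\tau,\tau'\ge K^{30},\ |\tau-\tau'|\le2K^{20}.
\end{equation}

\begin{lema}\label{lem:outer}
If $\tau\ge K^{30}$ and $s+\tau\le K^{32}$, then for every interval $I\subset(-\infty,4\ell]$,
$$
v_{s+\tau}(I)=A_s(\tau)\int_Iy_+\,\d y+O\big(K^{-4}\ell^2A_s(\tau)+\ell^3\tau^{-3/2}n_s+e^{-cK^2}\big).
$$
\end{lema}

\begin{proof}
By Lemma~\ref{lem:balance}(ii), $v_{s+\tau}(I)$ lies between the values given by the problems in two fixed half-lines. Up to negligible errors, we may discard the starting points $z>K^{33}$ and replace $Y$ by $\sigma B$. For the upper bound we then kill at $-2K^2$ and enlarge $I$ by $K^2$ at each end. For the lower bound we kill at $2K^2$ and shrink $I$ in the same way.

By \eqref{eq:kernel}, the points $z\le\ell$ contribute $O(\ell^3\tau^{-3/2}n_s)$. The points $K^{17}<z\le K^{33}$ reach $(-\infty,5\ell]$ at time $\tau$ with negligible probability, since $K^{34}/\tau\ge K^2$. For $\ell<z\le K^{17}$ and $y\le5\ell$, formula \eqref{eq:kernel} shows that the density of $z+\sigma B_\tau$ killed at $\pm2K^2$ is
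$$
\sqrt{\frac2\pi}\,\frac{z\,e^{-\frac{z^2}{2\sigma^2\tau}}}{\sigma^3\tau^{3/2}}\,(y\mp2K^2)_+\,(1+O(K^{-4})).
$$
Indeed, $K^2/z$, $K^2z/\tau$, $\ell^2/\tau$ and $\ell z/\tau$ are all $O(K^{-4})$. The integral of $(y\mp2K^2)_+$ over the modified interval is $\int_Iy_+\,\d y+O(K^2\ell)$, and $K^2\ell=K^{-4}\ell^2$.
\end{proof}

The slope of the linear profile determines the position of the wave.

\begin{lema}\label{lem:inner}
Let $2K^{20}\le t\le K^{32}$. Assume that there is $A>0$ with $|\log A|\le2\lambda K$ such that
\begin{equation}\label{eq:linear}
v_u(I)=A\int_Iy_+\,\d y+O(K^{-4}\ell^2A)
\end{equation}
for all $u\in[t-2K^{20},t]$ and all intervals $I\subset(-\infty,4\ell]$. If $c_*e^{\lambda\beta}=A$, then
$$
\|F(t,at+\cdot)-w(\cdot-\beta)\|=O(K^{-2}).
$$
\end{lema}

\begin{proof}
We first turn \eqref{eq:linear} into the pointwise estimate
\begin{equation}\label{eq:point}
V(u,y)=\frac{Ay}\lambda\,(1+O(K^{-2}))\quad\text{for }t-K^{20}\le u\le t,\ \ell\le y\le2\ell.
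\end{equation}
Let $g(x)=e^{-\lambda x}\mathbf 1_{\{x>0\}}$ and $q(x)=\E g(x+Y_{K^8})$. Then $\int q=1/\lambda$ and $\int xq(x)\,\d x=1/\lambda^2$.

We claim that the total variation of $q$ is $O(K^{-4})$. The density of the sum of two jumps dominates a multiple of the uniform density on some interval. Group the jumps in pairs. Outside an event of probability $e^{-cK^8}$, the variable $Y_{K^8}$ is then, conditionally, a translate of a sum of at least $cK^8$ independent uniform variables. The density of such a sum is unimodal and $O(K^{-4})$. Since $g$ is integrable and has bounded variation, the claim follows.

Apply Lemma~\ref{lem:balance}(i) to $g(\cdot-y)$ between the times $u-K^8$ and $u$. In this time $Y$ moves farther than $\ell/4$ with negligible probability. The measures $\mu$ live in $(-\infty,K]$ and have mass at most $e^{\lambda K}$, so their term is negligible. So is the contribution of the starting points outside $J=[y-\ell/2,y+\ell/2]$. Hence
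$$
V(u,y)=\int_Jq(z-y)\,v_{u-K^8}(\d z)+O(e^{-cK^2}).
$$
Integrating by parts and using \eqref{eq:linear}, we may replace $v_{u-K^8}(\d z)$ by $Az\,\d z$ with an error $O(K^{-8}\ell^2A)=O(K^{-2}\ell A)$. Extending the integral to $\R$ has a negligible cost and gives $A(y/\lambda+1/\lambda^2)$. This proves \eqref{eq:point}.

We now compare with waves. Note that $|\beta|\le3K$. Let $W_\pm(y)=e^{\lambda y}w(y-\beta\mp C_1K^{-2})$. By \eqref{eq:W} and \eqref{eq:point}, if $C_1$ is large,
$$
W_-\le V\le W_+\quad\text{in }[t-K^{20},t]\times[\ell,2\ell].
$$
Let $D$ be either $(V-W_+)_+$ or $(W_--V)_+$. During this time interval, $D$ vanishes for $y\in[\ell,2\ell]$. It also vanishes for $y\le-4K$, where all three functions equal $e^{\lambda y}$. Moreover, $D\le e^{\lambda y}$ everywhere. Since $F$ and $w$ are nonincreasing, $D\le CA\ell e^{\lambda(y-2\ell)}$ for $y\ge2\ell$.

Given $y\in(-4K,\ell)$, we use Lemma~\ref{lem:balance}(iii), stopping when $y-Y$ leaves this interval or at time $K^{20}$. In each time interval of length $\ell^2$ the process leaves with probability at least $c$. Hence the paths that do not leave contribute at most $e^{\lambda\ell}e^{-cK^8}$. The only other paths that contribute are those that land beyond $2\ell$, which requires a jump $x<-\ell$ of $Y$. They give at most
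$$
CA\ell\,K^{20}\int_{-\infty}^{-\ell}e^{\lambda(-x-\ell)}e^{\lambda x}\rho(x)\,\d x\le CA\ell K^{20}e^{-\lambda\ell}.
$$
Therefore $e^{-\lambda y}D(t,y)\le e^{-cK^6}$ for all $y\le\ell$. As $w$ is Lipschitz, this gives the desired estimate in that range. For $y\ge\ell$, both $F(t,at+y)$ and $w(y-\beta)$ are at most $CA\ell e^{-\lambda\ell}$.
\end{proof}

It remains to find a restarting time at which the mass near the boundary plays no role.

\begin{teo}\label{teo:flat}
There are $K_0$ and $C$ with the following property. If a solution to Problem {\rm (FB)} satisfies \eqref{eq:flat} for an integer $K\ge K_0$, then for some $\beta\in\R$,
$$
\|F(K^{32},\cdot)-w(\cdot-\beta)\|\le CK^{-2}.
$$
\end{teo}

\begin{proof}
By Lemma~\ref{lem:tail}, for $s\le K^{32}$,
$$
\tfrac12e^{-\lambda K}\le e^{-\lambda K}(1-F(s,as+\ell))\le n_s\le C\ell^2e^{\lambda K}.
$$
Thus $n_s$ cannot be halved $K^2-2$ times in a row. Let $\tau_0=K^{30}$. There is then $s=j\tau_0$, with $0\le j\le K^2-3$, such that $n_s\le2n_{s+\tau_0}$. Lemma~\ref{lem:outer} with $I=(-\infty,\ell]$ gives
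$$
n_s\le C\ell^2A_s(\tau_0)+CK^{-27}n_s+Ce^{-cK^2},
$$
and hence $n_s\le C\ell^2A_s(\tau_0)$. Since $\tau^{3/2}A_s(\tau)$ is nondecreasing,
$$
\ell^3\tau^{-3/2}n_s\le CK^{-27}\ell^2A_s(\tau)\quad\text{for all }\tau\ge\tau_0 .
$$
Let $t=K^{32}$ and $A=A_s(t-s)$. The last inequality and the lower bound for $n_s$ give $A\ge K^{-C}e^{-\lambda K}$, while Lemma~\ref{lem:tail} gives $A\le K^Ce^{\lambda K}$. So $|\log A|\le2\lambda K$, and \eqref{eq:linear} follows from Lemma~\ref{lem:outer} and \eqref{eq:slow}. We conclude by Lemma~\ref{lem:inner}.
\end{proof}

Letting $K\to\infty$, we see that $w$ is the only wave with speed $a$, up to translations. We also obtain convergence for light-tailed data.

\begin{teo}\label{teo:conv}
If $F_0(x)=O(x^ke^{-\lambda x})$ as $x\to\infty$ for some $k\ge0$, then
$$
\|F(t,\gamma(t)+\cdot)-w\|=O(t^{-1/16})\quad\text{as }t\to\infty.
$$
\end{teo}

\begin{proof}
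Here the constants may depend on $F_0$. By Lemma~\ref{lem:balance}(i),
$$
V(t,y)\le\E V(0,y-Y_t)\le C(1+y_+^k+t^{k/2}).
$$
Since $V(t,y)=e^{\lambda y}$ for $y<b(t)$, we get $b(t)\le C\log(2+t)$. Proposition~\ref{prop:lower} gives the matching lower bound. Let $K=\lfloor(t-1)^{1/32}\rfloor$. For large $t$, the solution restarted at time $t-1-K^{32}$ satisfies \eqref{eq:flat}. The result follows from Theorem~\ref{teo:flat} and Lemma~\ref{lem:centre}.
\end{proof}

\subsection{Refined asymptotics for the free boundary}
When $v_0$ has a finite first moment, the position of the free boundary is determined by the limit of this moment.

\begin{teo}\label{teo:shift}
If $\int_0^\infty xe^{\lambda x}f_0(\d x)<\infty$, then $M(t)=\int y\,v_t(\d y)$ has a limit $M_\infty\in(0,\infty)$, and
$$
\gamma(t)=at-\frac3{2\lambda}\log t+\frac1\lambda\log\Big(\sqrt{\frac2\pi}\,\frac{M_\infty}{c_*\sigma^3}\Big)+o(1)\quad\text{as }t\to\infty.
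$$
\end{teo}

\begin{proof}
Constants may again depend on $f_0$. Since $1=\int e^{-\lambda y}v_t(\d y)\le e^{-\lambda b(t)}v_0(\R)$, we have $b\le\bar b$ for some constant $\bar b$. Also $b(t)\ge-C\log(2+t)$. By Lemma~\ref{lem:balance}(ii) and \eqref{eq:KMT}, for large $s$,
$$
v_s(\R)\le Cs^{-1/2}\int(z_++\log s)\,v_0(\d z)\le Cs^{-1/2}\log s.
$$

Lemma~\ref{lem:balance}(i), applied to $1$, $y_+$ and $y_-$, gives
$$
\int_s^t\mu_u(\R)\,\d u\le v_s(\R),\qquad M(t)-M(s)=-\int_s^t\!\!\int y\,\mu_u(\d y)\,\d u.
$$
The measure $\mu_u$ lives in $(-\infty,\bar b]$, and the region $y<-(3/\lambda)\log s$ contributes $O(s^{-3}\log s)$ to the inner integral. Hence $|M(t)-M(s)|\le Cs^{-1/2}\log^2s$ for $s\le t\le2s$, and $M$ has a finite limit $M_\infty$.

By Lemma~\ref{lem:balance}(ii) and optional stopping, $\int(y-\bar b)_+\,v_t(\d y)$ is nondecreasing. It is eventually positive, by \eqref{eq:growth}. It differs from $M(t)$ by $O(v_t(\R)\log t)=o(1)$. Therefore $M_\infty>0$.

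For large $t$, take $K=\lfloor t^{1/31}\rfloor$ and $s=K^{22}$. Then \eqref{eq:flat} holds, and $\ell n_s\le CK^{-5}\log K$. In particular $\int_{(-\infty,\ell]}|z|\,v_s(\d z)\to0$. Moreover, for every $\varepsilon>0$,
$$
\int_{z>\varepsilon\sqrt t}z\,v_s(\d z)\le2\int_{z>\varepsilon\sqrt t/2}z\,v_0(\d z)+2v_0(\R)\,\E[Y_s;Y_s>\varepsilon\sqrt t/2]\to0,
$$
because $\E Y_s^4\le Cs^2=o(t^{3/2})$. It follows that $A=A_s(t-s)$ satisfies
$$
t^{3/2}A\to\sqrt{2/\pi}\,\sigma^{-3}M_\infty.
$$
Since $\ell n_s=o(K^{-4})$, Lemma~\ref{lem:outer} and \eqref{eq:slow} give \eqref{eq:linear}. Lemmas~\ref{lem:inner} and~\ref{lem:centre} now yield $b(t+1)=\lambda^{-1}\log(A/c_*)+O(K^{-2})$.
\end{proof}

\section{The system with $N$ particles}\label{sect:N}

We turn to the model of Durrett and Remenik described in the Introduction.

\medskip

\noindent\emph{Notation. } We write $F^N(t,x)$ for the fraction of particles in $(x,\infty)$ at time $t$, and $\gamma^N(t)$ for the position of the leftmost one, which is nondecreasing. Let $U^N(t,x)$ be $F^N(0,x)$ plus $1/N$ times the number of births in $(x,\infty)$ up to time $t$. The distance to the wave is
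$$
\mathcal D(t)=\|F^N(t,\gamma^N(t)+\cdot)-w\|\le1.
$$

\subsection{Comparison with the free boundary problem}
We need a quantitative form of the hydrodynamic limit of \cite{DR} which is uniform in the initial configuration.

\begin{lema}\label{lem:hydro}
Fix an initial configuration, and let $F$ solve Problem {\rm (FB)} with $F_0=F^N(0,\cdot)$. Then $F^N=\min\{1,U^N\}$, and
$$
\sup_x\E|U^N(t,x)-U(t,x)|\le e^t\sqrt{t/N}.
$$
\end{lema}

\begin{proof}
A birth in $(x,\infty)$ raises $F^N(\cdot,x)$ by $1/N$, unless this quantity is already $1$. Other births do not change it. This gives the first statement. Births in $(x,\infty)$ occur at rate $N(\rho*F^N)(t,x)\le N$. Hence $U^N(t,x)-F_0(x)-\int_0^t(\rho*F^N)(u,x)\,\d u$ is a martingale with variance at most $t/N$. Since $|F^N-F|\le|U^N-U|$, the supremum $h(t)$ in the statement satisfies $h(t)\le\sqrt{t/N}+\int_0^th$. We conclude by Gronwall's lemma.
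\end{proof}

\subsection{Asymptotic behaviour}
The particles are close to the wave unless they are about to move faster than it.

\begin{prop}\label{prop:speed}
Let $N$ be large, $K=\lfloor(\frac1{20}\log N)^{1/70}\rfloor$ and $H=K^{70}$. For every initial configuration,
$$
\E\mathcal D(K^{32}+1)\le\frac CK\Big(\E[\gamma^N(H+1)-\gamma^N(0)]-aH+C\log K\Big).
$$
\end{prop}

\begin{proof}
We may assume that $\gamma^N(0)=0$. Let $F$ be as in Lemma~\ref{lem:hydro}. Up to time $H+1$, the bound in that lemma is at most $N^{-2/5}$.

If $x<\gamma(H)$, then $U(H+1,x)\ge1+p$. Hence
$$
\P(\gamma^N(H+1)\le x)=\P(U^N(H+1,x)<1)\le N^{-2/5}/p.
$$
As $\gamma^N\ge0$, this implies $\E\gamma^N(H+1)\ge(1-N^{-2/5}/p)(aH+b(H))$. Since $b(H)\ge-C\log K$ by Proposition~\ref{prop:lower}, the expression in parentheses in the statement is at least $1+\frac12b(H)_+$ if its constant is large enough. The result is therefore trivial when $b(H)>K/2$.

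Suppose that $b(H)\le K/2$. Proposition~\ref{prop:lower}, applied in $[0,u]$ and in $[u,H]$, gives \eqref{eq:flat}. Let $t=K^{32}$. By Theorem~\ref{teo:flat} and Lemma~\ref{lem:centre}, there are $\beta\in\R$ and points $x_\pm=\beta+O(K^{-2})$ such that
$$
\|F(t+1,\cdot)-w(\cdot-\beta)\|\le CK^{-2},\qquad \pm(1-U(t+1,x_\pm))\ge cK^{-2}.
$$
Thus $x_-\le\gamma^N(t+1)\le x_+$, except on an event of probability $O(K^2N^{-2/5})$.

Now apply Lemma~\ref{lem:hydro} at the points where $w(\cdot-\beta)$ takes the values $j/K$, $0<j<K$. By monotonicity in $x$,
$$
\E\|F^N(t+1,\cdot)-w(\cdot-\beta)\|\le K^{-1}+CK^{-2}+KN^{-2/5}.
$$
Since $w$ is Lipschitz, $\E\mathcal D(t+1)\le C/K$, as required.
\end{proof}

On average the particles cannot move faster than $a$. This gives the selection principle.

\begin{teo}\label{teo:selection}
For every $N\ge2$ and every initial configuration,
$$
\limsup_{T\to\infty}\frac1T\int_0^T\E\mathcal D(t)\,\d t\le C(\log N)^{-1/80}.
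$$
In particular, under any stationary law of the system seen from its leftmost particle,
$$
\E\|F^N(\gamma^N+\cdot)-w\|\le C(\log N)^{-1/80}.
$$
\end{teo}

\begin{proof}
We may assume that $N$ is large. Let $x_i(t)$ be the positions of the particles. Ignoring the removals, we get
$$
\E\sum_ie^{\lambda x_i(t)}\le e^{a\lambda t}\sum_ie^{\lambda x_i(0)}.
$$
By Jensen's inequality, $\E\gamma^N(t)\le at+\max_ix_i(0)$. Hence, as $T\to\infty$,
$$
\E\int_0^T(\gamma^N(s+H+1)-\gamma^N(s))\,\d s=\E\int_0^{H+1}(\gamma^N(T+s)-\gamma^N(s))\,\d s\le a(H+1)T+O(1).
$$
Apply Proposition~\ref{prop:speed} to the configuration at time $s$, take expectations, and average over $s\in[0,T]$. The upper limit in the statement is then at most $CK^{-1}\log K\le C(\log N)^{-1/80}$.

For a stationary law, we integrate this bound over the initial configuration and use Fatou's lemma, which applies because $0\le\mathcal D\le1$.
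\end{proof}

\section{The problem with discrete generations}\label{sect:discrete}

In the discrete time model, every particle is replaced at each step by $m\ge2$ children, whose displacements are independent with density $\rho$. The $N$ rightmost children are kept.

\medskip

\noindent\emph{Notation. } Now $\varphi(\theta)=\log\big(m\int e^{\theta x}\rho(x)\,\d x\big)$. We assume \eqref{eq:H} for this function, and also that $\int|x|\rho(x)\,\d x<\infty$. As before, $a=\varphi'(\lambda)$ and $\sigma^2=\varphi''(\lambda)$. Translating $\rho$ only adds a constant speed to all the particles. We may therefore assume that $e^p:=m\int_0^\infty\rho>1$, which implies $a>0$. Times are integers, and constants may depend on $m$.

\medskip

\noindent\textsc{Problem (D)}: Given $F_0$ as in Problem (FB), define
$$
U(t+1,\cdot)=m\rho*F(t,\cdot),\qquad F(t+1,\cdot)=\min\{1,U(t+1,\cdot)\}.
$$

\subsection{The minimal wave}
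Let $Y$ be the centred random walk for which $Y_1+a$ has density $me^{\lambda(x-a)}\rho(x)$. Define $\psi$ and $w$ from $Y$ as in Section~\ref{sect:FB}, so that \eqref{eq:W} holds. Conditioning on the first step gives $\psi(y)=\E\psi(y-Y_1)$ for $y>0$. Multiplying by $e^{-\lambda y}$ and integrating,
$$
w(y)=m(\rho*w)(y+a)\quad\text{for }y\ge0.
$$
The right-hand side is nonincreasing in $y$, so it is at least $1$ for $y<0$. Hence $w(x-at)$ solves Problem (D).

\subsection{Asymptotic behaviour}

\begin{teo}
Theorems~\ref{teo:flat}, \ref{teo:conv} and~\ref{teo:shift} hold for Problem {\rm (D)}, and Theorem~\ref{teo:selection} holds for the particle system with discrete generations, with sums in place of time integrals.
\end{teo}

\begin{proof}
We go through the steps at which the form of the evolution was used.

With $P_t$ the convolution with $(m\rho)^{*t}$, inequality \eqref{eq:sub} and the first inequality in \eqref{eq:growth} are immediate. The latter shows that $\gamma$ is nondecreasing. The second inequality in \eqref{eq:growth} holds if $\delta$ is such that $\int_{a+\delta}^\infty\rho>0$. Such a $\delta$ exists because $Y_1$ is centred and not constant.

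We have $f_t=m\rho*f_{t-1}-\widehat R_t$, where $\widehat R_t\ge0$ has mass $m-1$ and lives in $(-\infty,\gamma(t)]$. Induction gives Lemma~\ref{lem:balance}, with a sum over $s<u\le t$ in (i) and with $R_u$ of mass $m-1$.

The function $m\rho*w$ is $C^1$, since $w'$ is bounded. At the point $a$ it equals $1$ and has derivative $-c_*\psi(0^+)$. This is not zero, because $\psi(0^+)\ge\E\mathcal H>0$. Lemma~\ref{lem:centre} follows, since $U(t+1,\cdot)$ differs by at most $m\varepsilon$ from $m(\rho*w)(\cdot-\beta)$.

Estimate \eqref{eq:KMT} still holds, and $\E e^{-\lambda Y_\tau}=m^\tau$. In Lemma~\ref{lem:inner} we group the steps in pairs, and the integral that controls long jumps is replaced by
$$
\E[e^{\lambda(-Y_1-\ell)};\,Y_1<-\ell]\le me^{-\lambda\ell}.
$$
The rest of Section~\ref{sect:FB} uses only these facts.

For the particles, let $U^N(t,x)$ be $1/N$ times the number of children born in $(x,\infty)$ at step $t$. Then $F^N=\min\{1,U^N\}$. Given the previous generation, $U^N(t,x)$ has mean $m(\rho*F^N)(t-1,x)$ and variance at most $m/N$. Thus Lemma~\ref{lem:hydro} holds with the bound $Cm^t/\sqrt N$. In Proposition~\ref{prop:speed} we take $K=\lfloor(\frac1{20}\log_mN)^{1/70}\rfloor$, and we use that $U(H+1,x)\ge e^p$ for $x<\gamma(H)$.

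The only new point is that $\gamma^N$ need not be monotone. Each of its increments is at least the $N$-th largest of the $mN$ displacements, which we call $\zeta$. Since $m\int_0^\infty\rho>1$, the probability that fewer than $N$ out of $mN-1$ displacements are positive is $O(e^{-cN})$. Bounding $\zeta_-$ by the sum of the absolute values of the displacements, we get $\E\zeta_-\le CNe^{-cN}$. Hence $\E\gamma^N(t)$ is finite, and the lower bound for $\E\gamma^N(H+1)$ in the proof of Proposition~\ref{prop:speed} loses only $CHNe^{-cN}=o(1)$. The proof of Theorem~\ref{teo:selection} is unchanged.
\end{proof}

\end{document}
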